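\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\fraka}{\mathfrak{a}}
\newcommand{\frakn}{\mathfrak{n}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\injrad}{inj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Comm}{Comm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Non-divergence for discrete subgroups]{Non-divergence of unipotent flows for arbitrary discrete subgroups of Lie groups}
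\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a real Lie group and $\Gamma$ a discrete subgroup, possibly of infinite covolume. Ratner asked whether every unipotent trajectory on $G/\Gamma$ spends most of its time where the injectivity radius is bounded below. For lattices this is due to Margulis and Dani. For other discrete subgroups, Buenger--Zheng proved it in rank one groups and their products, under restrictions on elliptic elements. We give a positive answer for all $G$ and all $\Gamma$, with a polynomial estimate whose constants depend only on $G$. We also show that the typical injectivity radius along a trajectory is governed by the compact abelian orbits normalized by the flow, and we obtain a similar criterion for translates of pieces of orbits of other subgroups. The proofs carry a geometry of numbers criterion of R.~Zhang from the space of lattices to the Lie algebra of $G$, where a lattice structure exists only at small scales.
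\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $G$ be a real Lie group of dimension $n\geq 2$ and let $\Gamma$ be a discrete subgroup of $G$. Fix a Euclidean norm on the Lie algebra $\frakg$. For $x\in G/\Gamma$ put
\begin{equation*}
 L_x:=\{X\in\frakg \mid \exp(X)x=x\},\qquad
 \injrad(x):=\min\Big\{1,\inf_{0\neq X\in L_x}\norm{X}\Big\}.
\end{equation*}
Up to a bounded factor, $\injrad(x)$ is the injectivity radius at $x$, truncated at $1$. When $\Gamma$ is a lattice, a sequence leaves every compact set exactly when its injectivity radius tends to zero \cite[Theorem 1.12]{Rag72}. For a general $\Gamma$, Ratner took the latter property as the definition of divergence.

Let $U=\{u_t\}$ be a unipotent one-parameter subgroup, meaning that each $\Ad(u_t)$ is unipotent. The following question goes back to Ratner \cite[p.~230]{Rat90}. We use the formulation of \cite[Conjecture 1.1]{BZ17}.
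\begin{equation}\label{eqQuestion}
 \text{Is }\ \lim_{\delta\to0}\ \limsup_{T\to\infty}\ \frac1T
 \Leb\{t\in[0,T]\mid \injrad(u_tx)<\delta\}=0\ \text{ for every }x\,?
\end{equation}

For lattices the answer is yes, by the work of Margulis \cite{Mar71} and Dani \cite{Dan84,Dan86}. Kleinbock--Margulis \cite{KM98} obtained a polynomial rate on $\SL_N(\R)/\SL_N(\Z)$. The proof for a general lattice rests on two cases:
\begin{itemize}
 \item[1.] $\Gamma$ is arithmetic, and one works in the space of lattices of $\R^N$;
 \item[2.] $G$ has rank one, and one uses the description of the cusps.
\end{itemize}
Neither tool is available for a general discrete subgroup. The best result on (\ref{eqQuestion}) known to us beyond lattices is due to Buenger--Zheng.

\begin{thm}[\cite{BZ17}]
The answer to (\ref{eqQuestion}) is yes if $G$ is semisimple of real rank one and $\Gamma$ is virtually torsion-free; if $G$ is a product of rank one groups and no projection of $\Gamma$ to a factor contains a non-trivial elliptic element; and if $G$ is a product of copies of $\SL_2(\mathbb{C})$.
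\end{thm}

Their proof shows that during an excursion into the thin part, all short elements of the stabilizer come from one virtually nilpotent subgroup of $\Gamma$. This fails in higher rank. There is also an inequality of Gelander--Levit--Margulis \cite{GLM22} (see also \cite{GMSY26}) that controls the injectivity radius for all discrete subgroups of a semisimple group. It concerns random walks that are bi-invariant under a maximal compact subgroup, and does not address an individual trajectory.

Our first result answers (\ref{eqQuestion}) with no assumption on $G$ or $\Gamma$. Throughout, dependence on $G$ includes dependence on the norm.

\begin{thm}\label{thmRatner}
Let $0<\beta<4/n^2$. There is $C>0$, depending only on $G$ and $\beta$, such that for every discrete subgroup $\Gamma$, every unipotent one-parameter subgroup $\{u_t\}$, every $x\in G/\Gamma$ and all $T,\ep>0$,
\begin{equation*}
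 \Leb\{t\in[0,T]\mid \injrad(u_tx)<\ep\cdot\injrad(x)\}\leq C\ep^{\beta}T .
\end{equation*}
\end{thm}

The group $\Gamma$ may be infinitely generated and may have torsion. The proof uses neither arithmeticity nor reduction theory, even when $\Gamma$ is a lattice. One consequence is that averaging along a unipotent flow preserves discreteness.

\begin{coro}\label{coroChabauty}
On the Chabauty space of closed subgroups of $G$, every weak-$*$ limit of $\frac1T\int_0^T\delta_{u_t\Gamma u_{-t}}\,dt$ as $T\to\infty$ gives full mass to the discrete subgroups.
\end{coro}

Next we identify what can hold a trajectory in the thin part. By a \textbf{torus through} $x$ we mean a non-zero abelian subalgebra $\fraka\subset\frakg$ such that $\fraka\cap L_x$ is a lattice in $\fraka$. Then $\exp(\fraka)x$ is a compact torus, and its volume $\vol_x(\fraka)$ is the covolume of this lattice. For a subgroup $H$ of $G$ define
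\begin{equation*}
 \tau(H,x):=\min\Big\{1,\ \inf_{\fraka}\vol_x(\fraka)^{1/\dim\fraka}\Big\},
\end{equation*}
where $\fraka$ ranges over the $\Ad(H)$-stable tori through $x$, and $\inf\emptyset=\infty$.

\begin{thm}\label{thmUniform}
Let $0<\beta<4/n^2$. There is $C>0$, depending only on $G$ and $\beta$, with the following property. For all $\Gamma$, $U=\{u_t\}$ and $x$ as above, $\injrad(u_tx)\leq C\tau(U,x)$ for every $t$. Moreover, there is $T_0=T_0(U,x)$ such that for all $T\geq T_0$ and $\ep>0$,
\begin{equation*}
 \Leb\{t\in[0,T]\mid \injrad(u_tx)<\ep\cdot\tau(U,x)\}\leq C\ep^{\beta}T .
\end{equation*}
\end{thm}

This extends the dichotomy \cite[Theorem 1.3]{BZ17} to all $G$ and $\Gamma$. For lattices, compare \cite{Dan86,DM91}.

The same quantity governs translates. Write $\Comm(\Gamma)$ for the commensurator of $\Gamma$ in $G$.

\begin{thm}\label{thmTranslates}
Let $\Gamma$ be a discrete subgroup, and let $H$ be a non-trivial connected Lie subgroup of $G$ such that $\Ad(H\cap\Comm(\Gamma))$ is Zariski dense in $\Ad(H)$. Let $\mu_{\calO}$ be the restriction of a Haar measure of $H$ to a relatively compact open set $\calO\subset H$. There are $C,\beta>0$ such that for every $g\in G$, with $\tau_g:=\tau(gHg^{-1},g\Gamma)$, we have $\injrad(gh\Gamma)\leq C\tau_g$ for all $h\in\calO$, and
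\begin{equation*}
 \mu_{\calO}\{h\mid \injrad(gh\Gamma)<\ep\cdot\tau_g\}\leq C\ep^{\beta}
 \qquad\text{for all }\ep>0 .
\end{equation*}
\end{thm}

The hypothesis holds when $H\cap\Gamma$ is Zariski dense in $H$, and also when $\Gamma$ is arithmetic and $H$ is defined over $\Q$. In the arithmetic case, criteria of this kind are due to Eskin--Mozes--Shah \cite{EMS97} and to Zhang \cite[Theorem 1.3]{Zha20}, whose test uses the rational parabolic subgroups containing $H$.

Our model is the proof of Zhang's criterion on $\SL_N$ \cite[Section 4]{Zha20}. There the theorem of Kleinbock--Margulis reduces non-divergence to lower bounds for the covolumes of all rational subspaces. Geometry of numbers then shows that only the $H$-stable subspaces need to be tested. We carry out both steps with $L_x$ in the role of $\Z^N$. Theorem \ref{thmRatner} comes from the first step, and Theorems \ref{thmUniform} and \ref{thmTranslates} use both.

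The difficulty is that $L_x$ resembles a lattice only inside nilpotent subalgebras, so two ``rational'' subspaces cannot in general be added. We show by Minkowski's second theorem that the subspaces which have to be added are spanned by short vectors. The Zassenhaus lemma then places them in a common nilpotent subalgebra. The passage from Zassenhaus neighborhoods to lattices of logarithms already appears, for two-step nilpotent groups, in \cite{BZ17}.

\subsubsection*{Organization of the paper}

Section \ref{secPreliminary} introduces the substitute for rational subspaces. Section \ref{secOutline} states the two steps as Theorems \ref{thmGood} and \ref{thmStable} and derives the results above from them. These two theorems are proved in Sections \ref{secGood} and \ref{secStable}.

\section{Preliminaries}\label{secPreliminary}

\subsection{Notations}

We use the following conventions:
\begin{itemize}
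 \item $\wedge^k\frakg$ carries the induced Euclidean norm, and $g\cdot w$ denotes the adjoint action of $g\in G$;
 \item $B(r)$ is the closed ball of radius $r$ about $0$ in $\frakg$;
 \item for a discrete subgroup $\Lambda\subset\frakg$ with basis $X_1,\dots,X_k$, its covolume in its span is $\norm{\Lambda}:=\norm{X_1\wedge\dots\wedge X_k}$, and $\norm{\{0\}}:=1$;
 \item a cube is a closed cube in $\R^d$, $d\geq1$, with sides parallel to the axes. Its dyadic subcubes are obtained by repeatedly halving the sides.
\end{itemize}
The set $L_x$ is closed, is stable under multiplication by integers, and has $0$ as an isolated point. Also $L_{gx}=g\cdot L_x$. In particular, the sets $\{x\mid\injrad(x)<\delta\}$ are open.

\subsection{The Zassenhaus lemma}

The next lemma is a form of the theorem of Zassenhaus and Kazhdan--Margulis (\cite{KaM68}, \cite[Theorem 8.16]{Rag72}). We include the argument because we need the statement for logarithms.

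\begin{lem}\label{lemZassenhaus}
There is $r_0\in(0,1]$, depending only on $G$, such that for every $\Gamma$ and $x\in G/\Gamma$, the set $L_x\cap B(r_0)$ spans a nilpotent subalgebra of $\frakg$.
\end{lem}

\begin{proof}
Let $\exp$ be injective on $B(r_1)$. Choose $r_0\leq\min\{1,r_1\}$ so small that for all $X,Y\in B(r_0)$:
\begin{itemize}
 \item $e^Ye^Xe^{-Y}e^{-X}=e^Z$ for some $Z$ with $\norm{Z}\leq\norm{X}/2$;
 \item the Campbell--Hausdorff series $Y*X$ converges to a logarithm of $e^Ye^X$ lying in $B(r_1)$;
 \item $e^{\ad Y}X\in B(r_1)$ and $\norm{\ad Y}\leq1$.
\end{itemize}
The first condition can be met because the logarithm of the commutator is $O(\norm{X}\norm{Y})$.

The set $S:=L_x\cap B(r_0)$ is finite. Let $V_r$ be the linear span of $S\cap B(r)$. We claim that $[Y,X]\in V_{\norm{X}/2}$ for all $X,Y\in S$, and argue by induction on $\norm{X}$. Let $X\neq0$. By the inductive hypothesis, $V:=V_{\norm{X}/2}$ is stable under $\ad(S)$. The vector $Z$ above lies in $S\cap V$, and injectivity of $\exp$ gives $e^{\ad Y}X=Z*X$. Apart from $X$, each term of $Z*X$ is a multiple of a vector obtained from $Z$ by applying $\ad X$ and $\ad Z$ repeatedly. Hence $(e^{\ad Y}-1)X\in V$. The power series of $t/(e^t-1)$ converges at $t=\ad Y$ to an operator preserving $V$. Applying it gives $[Y,X]\in V$.

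Thus $[V_{r_0},V_r]\subset V_{r/2}$ for all $r$. Since $V_r=0$ for small $r$, the lemma follows.
\end{proof}

\subsection{Admissible subspaces}

Let $x\in G/\Gamma$.
\begin{itemize}
 \item A linear subspace $W\subset\frakg$ is \textbf{$x$-admissible} if it is spanned by $W\cap L_x$ and is contained in a nilpotent subalgebra of $\frakg$.
 \item For such $W$, let $\Lambda_W$ be the additive group generated by $W\cap L_x$.
\end{itemize}
The map $W\mapsto g\cdot W$ is a bijection from $x$-admissible to $gx$-admissible subspaces, and it carries $\Lambda_W$ to the group attached to $g\cdot W$ and $gx$.

The following lemma belongs to the classical theory of Malcev (see \cite[Chapter 6]{Seg83}).

\begin{lem}\label{lemMalcev}
There is a positive integer $q$, depending only on $n$, such that:
\begin{enumerate}
 \item if $X,Y\in L_x$ lie in a common nilpotent subalgebra, then $q[X,Y]\in L_x$;
 \item if $W$ is $x$-admissible, then $\Lambda_W$ is a lattice in $W$ and $q\Lambda_W\subset L_x$.
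\end{enumerate}
\end{lem}

\begin{proof}
A nilpotent subalgebra $\frakn$ has class at most $n$. It is a group under the Campbell--Hausdorff product, and $\exp:\frakn\to G$ is a homomorphism. So $\frakn\cap L_x$ is a subgroup.

Consider the free nilpotent Lie algebra over $\Q$ of class $n$ on two generators. As a group, it is the rational Malcev completion of the subgroup they generate. Each of its elements therefore has a positive multiple in that subgroup. Applying this to the sum and the bracket of the generators, we get $q_1=q_1(n)$ such that
\begin{equation*}
 q_1(X+Y)\in L_x,\quad q_1[X,Y]\in L_x\qquad\text{for all }X,Y\in\frakn\cap L_x .
\end{equation*}
By induction on $j$,
\begin{equation}\label{eqSums}
 q_1^{\,j}(\Z Y_1+\dots+\Z Y_j)\subset L_x\qquad\text{for all }Y_1,\dots,Y_j\in\frakn\cap L_x .
\end{equation}

Let $W\neq0$ be $x$-admissible, and consider all lattices of $W$ having a basis in $L_x$. By (\ref{eqSums}), their non-zero vectors have length at least $q_1^{-n}\injrad(x)$. So their covolumes have a positive infimum $v$. Choose one of them, $M$, with $\norm{M}<2v$.

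For $Y\in W\cap L_x$ put $M':=M+\Z Y$. By (\ref{eqSums}), $q_1^{n+1}M'\subset L_x$. Hence $M'$ is a lattice and $\norm{q_1^{n+1}M'}\geq v$, which gives $[M':M]\leq 2q_1^{n(n+1)}$. With $q_2:=(2q_1^{n(n+1)})!$ we obtain $q_2Y\in M$. Therefore $M\subset\Lambda_W\subset q_2^{-1}M$, and $q:=q_1^nq_2$ has both properties.
\end{proof}

\begin{lem}\label{lemMinkowski}
There is $b\geq1$, depending only on $n$, with the following property. Let $W$ be $x$-admissible of dimension $k\geq1$, and suppose that every non-zero vector of $W\cap L_x$ has length at least $\ell>0$. Then
\begin{enumerate}
 \item $\ell\leq b\norm{\Lambda_W}^{1/k}$;
 \item $W$ is spanned by vectors of $L_x$ of length at most $b\norm{\Lambda_W}\ell^{1-k}$.
\end{enumerate}
\end{lem}

\begin{proof}
By Minkowski's second theorem, the successive minima $\lambda_1\leq\dots\leq\lambda_k$ of $\Lambda_W$ satisfy $\lambda_1\cdots\lambda_k\leq b_0\norm{\Lambda_W}$ for some $b_0=b_0(n)\geq1$. Since $q\Lambda_W\subset L_x$, we have $\lambda_1\geq\ell/q$, and $W$ is spanned by vectors of $L_x$ of length at most $q\lambda_k$. Take $b:=q^nb_0$.
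\end{proof}

\subsection{Good maps}

Let $Q\subset\R^d$ be a cube, $C\geq1$ and $\alpha>0$. Adapting \cite{KM98}, we call a continuous map $\varphi:Q\to G$ \textbf{$(C,\alpha)$-good} if for every $k$, every non-zero $w\in\wedge^k\frakg$, every cube $R\subset Q$ and every $\theta>0$,
\begin{equation*}
 \Leb\Big\{z\in R\ \Big|\ \norm{\varphi(z)\cdot w}\leq\theta\sup_R\norm{\varphi\cdot w}\Big\}\leq C\theta^{\alpha}\Leb(R).
\end{equation*}
Put $\kappa:=(2^dC)^{-1/\alpha}\in(0,1)$. The definition gives, for measurable $E\subset R$,
\begin{equation}\label{eqDoubling}
 \Leb(E)\geq2^{-d}\Leb(R)\implies
 \sup_E\norm{\varphi\cdot w}\geq\kappa\sup_R\norm{\varphi\cdot w}.
\end{equation}

Let $H$ be a connected Lie subgroup of dimension $d$. A \textbf{good chart} of $H$ is the restriction $\chi:Q\to H$ of an analytic local parametrization to a cube, such that the maps $g\chi$, $g\in G$, are all $(C,\alpha)$-good with the same $C$ and $\alpha$. Let $\calF_H$ be the space spanned by the constants and the matrix coefficients of $H$ on all $\wedge^k\frakg$. It is a finite-dimensional space of analytic functions on $H$, stable under translations. It contains each coordinate of $h\mapsto gh\cdot w$, for all $g$ and $w$.

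\begin{lem}\label{lemGoodMaps}
\begin{enumerate}
 \item A unipotent one-parameter subgroup is $(C,4/n^2)$-good on every interval, with $C$ depending only on $n$.
 \item Every point of $H$ is interior to the image of a good chart.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to prove the corresponding inequality for each coordinate of $\varphi\cdot w$ in an orthonormal basis, since one can apply it to the coordinate with the largest supremum on $R$.

(1) Write $\Ad(u_t)=e^{tN}$, with $N$ strictly upper triangular in a basis $(e_i)$. Acting as a derivation on $e_{i_1}\wedge\dots\wedge e_{i_k}$, it lowers $i_1+\dots+i_k$. Thus $u_t\cdot w$ is a polynomial of degree at most $k(n-k)\leq n^2/4$. Real polynomials of degree at most $D$ satisfy the inequality with $\alpha=1/D$ and $C=C(D)$ \cite[Proposition 3.2]{KM98}.

(2) By \cite[Proposition 3.4]{KM98}, if $1,f_1,\dots,f_m$ are linearly independent analytic functions on a connected open subset of $\R^d$, then every point has a neighborhood on which all their linear combinations satisfy the inequality with the same $C$ and $\alpha$. Passing from balls to cubes only shrinks the neighborhood and changes $C$. Apply this to a basis of $\calF_H$.
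\end{proof}

\section{Outline of the proof}\label{secOutline}

The two steps are stated in terms of the following data:
\begin{itemize}
 \item a discrete subgroup $\Gamma$ of $G$ and a point $x\in G/\Gamma$;
 \item a $(C,\alpha)$-good map $\varphi:Q\to G$ on a cube $Q\subset\R^d$;
 \item for each cube $R\subset Q$, the number
 \begin{equation*}
  s(R):=\min\Big\{1,\ \inf_W\ \sup_{z\in R}\norm{\varphi(z)\cdot\Lambda_W}^{1/\dim W}\Big\},
 \end{equation*}
 where $W$ ranges over the non-zero $x$-admissible subspaces.
\end{itemize}
Lemma \ref{lemMinkowski}(1), applied at the point $\varphi(z)x$, gives
\begin{equation}\label{eqUpper}
 \injrad(\varphi(z)x)\leq b\,s(R)\qquad\text{for all }z\in R.
\end{equation}
In particular $s(R)>0$. The first step reverses this inequality for most $z$.

\begin{thm}\label{thmGood}
For $0<\beta<\alpha$ there is $C_1$, depending only on $G,d,C,\alpha,\beta$, such that for all $\ep>0$,
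\begin{equation*}
 \Leb\{z\in Q\mid\injrad(\varphi(z)x)<\ep\,s(Q)\}\leq C_1\ep^{\beta}\Leb(Q).
\end{equation*}
\end{thm}

The second step says that only stable tori need to be tested.

\begin{thm}\label{thmStable}
\begin{enumerate}
 \item There is $c>0$, depending only on $G$, such that for $\varphi(t)=u_t$ unipotent and any $x$, we have $s([0,T])\geq c\,\tau(U,x)$ for all large $T$.
 \item Let $\Gamma$ and $H$ be as in Theorem \ref{thmTranslates}, let $x$ be the identity coset, and let $\chi:Q\to H$ be a good chart. There is $c>0$ such that for every $g\in G$, the map $\varphi=g\chi$ satisfies $s(Q)\geq c\,\tau_g$.
\end{enumerate}
\end{thm}

We now derive the results of the introduction. If $h\in G$ preserves a torus $\fraka$ through $x$, then
\begin{equation}\label{eqDet}
 \norm{gh\cdot\Lambda_{\fraka}}=\big|\det(\Ad(h)|_{\fraka})\big|\cdot\norm{g\cdot\Lambda_{\fraka}},
 \qquad \norm{g\cdot\Lambda_{\fraka}}=\vol_{gx}(g\cdot\fraka).
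\end{equation}

\begin{proof}[Proof of Theorems \ref{thmRatner} and \ref{thmUniform}]
By Lemma \ref{lemGoodMaps}(1), Theorem \ref{thmGood} applies to $\varphi(t)=u_t$ on $[0,T]$ with $\alpha=4/n^2$. Taking $z=0$ in (\ref{eqUpper}) gives $s([0,T])\geq\injrad(x)/b$, and Theorem \ref{thmRatner} follows. Using Theorem \ref{thmStable}(1) instead gives the measure estimate of Theorem \ref{thmUniform}. Finally, $u_t$ has determinant one on each $U$-stable torus. So (\ref{eqDet}) and Lemma \ref{lemMinkowski}(1) give $\injrad(u_tx)\leq b\,\tau(U,x)$ for all $t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coroChabauty}]
For small $\delta$, the set $\{\exp X\mid 0<\norm{X}<\delta\}$ is open. The closed subgroups that miss it are discrete and form a Chabauty closed set. Let $x$ be the identity coset. By Theorem \ref{thmRatner}, each average gives this closed set mass at least $1-C(\delta/\injrad(x))^{\beta}$. Hence so does each limit. Let $\delta\to0$.
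\end{proof}

\begin{proof}[Proof of Theorem \ref{thmTranslates}]
The upper bound follows from (\ref{eqDet}) and Lemma \ref{lemMinkowski}(1), since $\Ad(\calO)$ is bounded. For the measure estimate, cover the closure of $\calO$ by finitely many good charts. In each of them the Haar measure has bounded density. Apply Theorems \ref{thmGood} and \ref{thmStable}(2) in each chart, with a common $\beta$, and add the estimates.
\end{proof}

\section{Non-divergence for good maps}\label{secGood}

This section proves Theorem \ref{thmGood}. We keep the data of Section \ref{secOutline}.

\subsection{Marked points}

The following is a variant of \cite[Theorem 4.1]{KM98} and \cite[Theorem 2.1]{Kle08}. Those results assume that only finitely many of the functions are small at each point, which can fail here. For example, take $G=\SL_2(\R)\times\R$ and $\Gamma=\{e\}\times\delta\Z$. Then $(0,\delta)$ spans an admissible plane with each non-zero logarithm of the identity of $\SL_2(\R)$. Working with dyadic cubes makes the assumption unnecessary.

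\begin{lem}\label{lemMarked}
Let $\calP$ be a partially ordered set whose chains have at most $m$ elements. For $W\in\calP$, let $\psi_W(z)=\norm{\varphi(z)\cdot w_W}$, where $w_W$ is a non-zero vector of some $\wedge^k\frakg$. Suppose that $\sup_Q\psi_W\geq\sigma>0$ for all $W$, and let $0<\theta\leq1$. Then, outside a Borel set of measure at most $mC\theta^{\alpha}\Leb(Q)$, every $z\in Q$ admits a possibly empty chain $\Sigma\subset\calP$ such that
\begin{itemize}
 \item[(a)] $\psi_W(z)\leq\sigma$ for all $W\in\Sigma$;
 \item[(b)] $\psi_W(z)\geq\kappa^m\theta\sigma$ for all $W\in\calP$ comparable with every member of $\Sigma$, including the members themselves.
\end{itemize}
\end{lem}

\begin{proof}
We use induction on $m$. The case $m=0$ is trivial. Call a dyadic subcube $R$ \emph{low} if $\sup_R\psi_W<\sigma$ for some $W$. If $z$ lies in no low cube, then $\psi_W(z)\geq\sigma$ for all $W$ by continuity, and the empty chain works.

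Every other point lies in a maximal low cube, and these cubes have disjoint interiors. Let $R$ be one of them. Since $Q$ is not low, $R$ has a parent, and the parent is not low. By (\ref{eqDoubling}), $\sup_R\psi_W\geq\kappa\sigma$ for all $W\in\calP$.

Choose $W_R$ with $\sup_R\psi_{W_R}<\sigma$. Discard the points of $R$ where $\psi_{W_R}\leq\theta\kappa\sigma$. They have measure at most $C\theta^{\alpha}\Leb(R)$. Let $\calP_R$ consist of the elements different from $W_R$ and comparable with it. Its chains have at most $m-1$ elements. Apply the inductive hypothesis to $R$, $\calP_R$ and $\kappa\sigma$, discarding a further set of measure at most $(m-1)C\theta^{\alpha}\Leb(R)$.

Each remaining $z\in R$ receives a chain $\Sigma'\subset\calP_R$. The chain $\Sigma:=\Sigma'\cup\{W_R\}$ satisfies (a). It satisfies (b) because an element comparable with all of $\Sigma$ either equals $W_R$ or lies in $\calP_R$. Summing over $R$ completes the proof.
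\end{proof}

\subsection{Case of nearby scales}

The proof in \cite{KM98} ends by adjoining a short vector to a member of the chain. In our setting the resulting subspace need not be admissible. The next proposition shows that it is admissible when the two scales being compared are close, relative to their distance from $r_0$. Put $C_0:=nC\kappa^{-n\alpha}$.

\begin{prop}\label{propOneStep}
Let $0<\eta\leq1$ and $0<\rho\leq\min\{s(Q),\,r_0\eta^n/b\}$. Then
\begin{equation*}
 \Leb\{z\in Q\mid\injrad(\varphi(z)x)<\eta\rho\}\leq C_0\eta^{\alpha}\Leb(Q).
\end{equation*}
\end{prop}

\begin{proof}
We may assume $\eta\leq\kappa^n$, since otherwise $C_0\eta^\alpha\geq1$. Let $\calP$ be the set of non-zero $x$-admissible subspaces, ordered by inclusion. Apply Lemma \ref{lemMarked} with
\begin{equation*}
 \psi_W(z)=\rho^{-\dim W}\norm{\varphi(z)\cdot\Lambda_W},\qquad m=n,\quad\sigma=1,\quad\theta=\kappa^{-n}\eta .
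\end{equation*}
The exceptional set has measure at most $C_0\eta^{\alpha}\Leb(Q)$. Fix $z$ outside it and put $y:=\varphi(z)x$. We show that $\injrad(y)\geq\eta\rho$.

Moving the chain by $\varphi(z)$, we obtain $y$-admissible subspaces $0=W_0\subsetneq W_1\subsetneq\dots\subsetneq W_l$, with $l\geq0$, such that
\begin{itemize}
 \item $\norm{\Lambda_{W_i}}\leq\rho^{\dim W_i}$ for all $i$;
 \item $\norm{\Lambda_W}\geq\eta\rho^{\dim W}$ for every non-zero $y$-admissible $W$ comparable with all the $W_i$.
\end{itemize}
Here and in the rest of the proof, the lattices are those attached to $y$.

Suppose that $X\in L_y\setminus W_i$, and that $W:=W_i+\R X$ is $y$-admissible and comparable with the whole chain. Since $\Lambda_{W_i}+\Z X\subset\Lambda_W$,
\begin{equation}\label{eqAdjoin}
 \eta\rho^{\dim W_i+1}\leq\norm{\Lambda_W}\leq\norm{\Lambda_{W_i}}\norm{X}\leq\rho^{\dim W_i}\norm{X}.
\end{equation}
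So $\norm{X}\geq\eta\rho$ for every such $X$.

First let $0\neq X\in L_y\cap W_l$. Choose $i$ with $X\in W_{i+1}\setminus W_i$. Then $W_i+\R X$ lies between $W_i$ and $W_{i+1}$, so it is admissible and comparable with the chain. Thus $\norm{X}\geq\eta\rho$.

If $k:=\dim W_l\geq1$, we may therefore apply Lemma \ref{lemMinkowski}(2) with $\ell=\eta\rho$. It shows that $W_l$ is spanned by vectors of $L_y$ of length at most
\begin{equation*}
 b\rho^k(\eta\rho)^{1-k}\leq b\eta^{-n}\rho\leq r_0 .
\end{equation*}

Now suppose that some $X\in L_y\setminus W_l$ has $\norm{X}<\eta\rho$. As $\eta\rho\leq r_0$, the space $W_l+\R X$ is spanned by vectors of $L_y\cap B(r_0)$. It is admissible by Lemma \ref{lemZassenhaus}, and it contains the whole chain. This contradicts (\ref{eqAdjoin}). Hence $\injrad(y)\geq\eta\rho$.
\end{proof}

\subsection{Proof of Theorem \ref{thmGood}}

We iterate Proposition \ref{propOneStep} by a stopping time argument, as in the John--Nirenberg inequality.

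\begin{proof}
Since $\beta<\alpha$, we can fix $a\in(0,1)$ so small that $\eta:=ba/\kappa$ satisfies $\eta\leq1$ and $C_0\eta^{\alpha}\leq a^{\beta}$. Put $\rho_0:=r_0\eta^n/b\leq1$.

\emph{Claim.} Let $R\subset Q$ be a cube and $0<\rho\leq\min\{s(R),\rho_0\}$. Then the set $\{z\in R\mid\injrad(\varphi(z)x)<a\rho\}$ is covered by dyadic subcubes $R'$ of $R$ which satisfy $s(R')\geq a\rho$ and whose measures sum to at most $a^{\beta}\Leb(R)$.

To see this, take the maximal dyadic subcubes $R'$ with $s(R')<a\rho/\kappa$. They have disjoint interiors, and they are proper because $a/\kappa\leq1$. Applying (\ref{eqDoubling}) to the parent of $R'$ gives $s(R')\geq a\rho$. By (\ref{eqUpper}), $\injrad(\varphi(z)x)<\eta\rho$ throughout each $R'$. So Proposition \ref{propOneStep}, applied on $R$, bounds their total measure by $a^{\beta}\Leb(R)$.

It remains to check the covering. If $\injrad(\varphi(z)x)<a\rho$, there is a non-zero $X\in L_x$ with $\norm{\varphi(z)\cdot X}<a\rho$. The line $\R X$ is $x$-admissible and $X\in\Lambda_{\R X}$. By continuity, $s<a\rho$ on every small enough dyadic cube containing $z$. So $z$ lies in some $R'$, and the claim is proved.

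Start with $\rho:=\rho_0s(Q)$ and apply the claim $j$ times. We get
\begin{equation*}
 \Leb\{z\in Q\mid\injrad(\varphi(z)x)<a^j\rho_0s(Q)\}\leq a^{j\beta}\Leb(Q)\qquad(j\geq0).
\end{equation*}
For $\ep\leq\rho_0$, choose $j$ with $a^{j+1}<\ep/\rho_0\leq a^j$. This gives the theorem with $C_1:=(a\rho_0)^{-\beta}$. For $\ep>\rho_0$ the estimate is trivial.
\end{proof}

\section{Reduction to stable subspaces}\label{secStable}

\subsection{Small subspaces}

Keep the data of Section \ref{secOutline} and write $s:=s(Q)$. Let $W$ be a non-zero $x$-admissible subspace.
\begin{itemize}
 \item For $K\geq1$, call $W$ \textbf{$K$-small} if $\sup_Q\norm{\varphi\cdot\Lambda_W}\leq(Ks)^{\dim W}$.
 \item Let $\fraka(W)$ be the last non-zero term of the lower central series of the Lie algebra generated by $W$.
\end{itemize}
If $s<1$, then $2$-small subspaces exist. The subalgebra $\fraka(W)$ is abelian, and every automorphism of $\frakg$ preserving $W$ also preserves $\fraka(W)$.

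In \cite[Proposition 4.2]{Zha20}, a subspace is enlarged by its translates until it becomes stable, and covolumes are controlled by an inequality for sums and intersections of sublattices. That inequality needs an ambient lattice. We use the following in its place.

\begin{prop}\label{propSmall}
For each $K\geq1$ there are $K'\geq K$ and $\delta_K\in(0,1)$, depending only on $K,G,d,C,\alpha$, such that whenever $s\leq\delta_K$:
\begin{enumerate}
 \item any sum of $K$-small subspaces is $x$-admissible and $K'$-small;
 \item if $W$ is $K$-small, then $\fraka(W)$ is a $K'$-small torus through $x$.
\end{enumerate}
\end{prop}

We first use the proposition, and prove it at the end of the section.

\subsection{Proof of Theorem \ref{thmStable}}

\begin{proof}[Proof of (1)]
The numbers $s([0,T])$ increase to a limit $s_{\infty}\in(0,1]$. Fix $T_0$ with $s([0,T_0])\geq s_\infty/2$. It suffices to bound $\tau(U,x)/s_{\infty}$ in terms of $G$. Put $K:=4q$. If $s_\infty>\delta_K$, the bound follows from $\tau\leq1$. So assume $s_\infty\leq\delta_K$.

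For each positive integer $T$, choose a non-zero $x$-admissible $W_T$ with
\begin{equation*}
 \sup_{0\leq t\leq T}\norm{u_t\cdot\Lambda_{W_T}}\leq(2s_\infty)^{\dim W_T}.
\end{equation*}
Along a subsequence, $\dim W_T=k$ is constant. The groups $q\Lambda_{W_T}\subset L_x$ have bounded covolumes and no non-zero vector shorter than $\injrad(x)$. By Mahler's criterion, along a further subsequence they have bases converging to linearly independent vectors $X_1,\dots,X_k$. These vectors lie in the closed set $L_x$. All iterated brackets of $n+1$ of them vanish, by continuity. Their span $W$ is therefore $x$-admissible.

The vector $w:=X_1\wedge\dots\wedge X_k$ satisfies $\norm{u_t\cdot w}\leq(2qs_\infty)^k$ for all $t\geq0$. A bounded polynomial is constant, so $W$ is $U$-stable. Since $X_i\in\Lambda_W$, we have $\norm{u_t\cdot\Lambda_W}\leq\norm{u_t\cdot w}$. Thus $W$ is $K$-small for $Q=[0,T_0]$. By Proposition \ref{propSmall}(2), $\fraka(W)$ is a $U$-stable $K'$-small torus through $x$. Evaluating at $t=0$ gives $\tau(U,x)\leq K's_\infty$.
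\end{proof}

\begin{proof}[Proof of (2)]
By Zariski density, there is a finite set $\Xi\subset H\cap\Comm(\Gamma)$ containing $e$ such that the linear span of $\Ad(\Xi)$ contains $\Ad(H)$. So every $\Xi$-stable subspace is $H$-stable.

For $\xi\in\Xi$, the group $\Gamma\cap\xi\Gamma\xi^{-1}$ has finite index in $\xi\Gamma\xi^{-1}$. Hence there is a positive integer $m$ with $m\,\xi\cdot L_x\subset L_x$ for all $\xi\in\Xi$. It follows that if $W$ is $x$-admissible, then so is $\xi\cdot W$, and $m\,\xi\cdot\Lambda_W\subset\Lambda_{\xi\cdot W}$.

Since $H$ is connected, the supremum over $\chi(Q)$ is a norm on $\calF_H$. Right translation by $\xi$ is a linear operator on this finite-dimensional space. So there is $D\geq1$ such that for all $g$, $w$ and $\xi\in\Xi$,
\begin{equation*}
 \sup_{z\in Q}\norm{g\chi(z)\xi\cdot w}\leq D\sup_{z\in Q}\norm{g\chi(z)\cdot w}.
\end{equation*}
Consequently, if $W$ is $K$-small for $\varphi=g\chi$, then each $\xi\cdot W$ is $mDK$-small.

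In the notation of Proposition \ref{propSmall}, put $K_0:=2$ and $K_{j+1}:=(mDK_j)'$. Let $\delta$ be the least of $\delta_{K_n}$ and the numbers $\delta_{mDK_j}$ for $0\leq j<n$. None of these constants depends on $g$. If $s>\delta$, then $s\geq\delta\tau_g$ and we are done.

Otherwise choose a $2$-small subspace $W_0$ and define
\begin{equation*}
 W_{j+1}:=\sum_{\xi\in\Xi}\xi\cdot W_j\qquad(0\leq j<n).
\end{equation*}
By Proposition \ref{propSmall}(1) and induction, $W_j$ is $K_j$-small. The sequence is increasing, so $W_{j+1}=W_j$ for some $j<n$. Hence $W_n$ is $\Xi$-stable, and therefore $H$-stable.

By Proposition \ref{propSmall}(2), $\fraka:=\fraka(W_n)$ is an $H$-stable $K_n'$-small torus through $x$. Fix $z_0\in Q$. Then (\ref{eqDet}) gives
\begin{equation*}
 \tau_g\leq\norm{g\cdot\Lambda_{\fraka}}^{1/\dim\fraka}\leq\norm{\Ad(\chi(z_0))^{-1}}\,K_n'\,s. \qedhere
\end{equation*}
\end{proof}

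\subsection{Proof of Proposition \ref{propSmall}}

\begin{proof}
By Theorem \ref{thmGood}, there is $c_0\in(0,1]$, depending only on $G,d,C,\alpha$, such that
\begin{equation*}
 Q_0:=\{z\in Q\mid\injrad(\varphi(z)x)\geq c_0s\}
\end{equation*}
has measure at least $\Leb(Q)/2$. Say that a subspace $V\neq0$ is \emph{$M$-spanned} if, for every $z\in Q_0$, the space $\varphi(z)\cdot V$ is spanned by vectors of $L_{\varphi(z)x}$ of length at most $Ms$. We compare this notion with smallness in both directions.
\begin{itemize}
 \item A $K$-small subspace is $M$-spanned for $M:=bK^nc_0^{-n}$. This is Lemma \ref{lemMinkowski}(2) at the point $\varphi(z)x$, with $\ell=c_0s$.
 \item For any $M_1\geq1$, an $M_1$-spanned $x$-admissible subspace $V$ is $(M_1/\kappa)$-small. Indeed, $\norm{\varphi(z)\cdot\Lambda_V}\leq(M_1s)^{\dim V}$ on $Q_0$ by Hadamard's inequality, and (\ref{eqDoubling}) bounds the supremum on $Q$.
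\end{itemize}
Put $\delta_K:=r_0/(2M)$ and assume $s\leq\delta_K$.

(1) A sum $V$ of $K$-small subspaces is $M$-spanned. Since $Ms\leq r_0$, Lemma \ref{lemZassenhaus} at any one $z\in Q_0$ shows that $\varphi(z)\cdot V$ lies in a nilpotent subalgebra. So $V$ is $x$-admissible, and hence $(M/\kappa)$-small.

(2) Let $j\leq n$ be the nilpotency class of the Lie algebra generated by $W$. Choose $b_1\geq1$ with $\norm{[X,Y]}\leq b_1\norm{X}\norm{Y}$ on $\frakg$. For $z\in Q_0$, take vectors of $L_{\varphi(z)x}$ of length at most $Ms\leq1$ that span $\varphi(z)\cdot W$. Their iterated brackets of length $j$ span $\varphi(z)\cdot\fraka(W)$. After multiplication by $q^{j-1}$, these brackets lie in $L_{\varphi(z)x}$ by Lemma \ref{lemMalcev}(1), and their norms are at most
\begin{equation*}
 (qb_1)^{j-1}(Ms)^j\leq(qb_1)^nMs .
\end{equation*}
Thus the abelian subalgebra $\fraka(W)$ is $x$-admissible and $(qb_1)^nM$-spanned. Its intersection with $L_x$ is an additive group, equal to $\Lambda_{\fraka(W)}$, so it is a torus through $x$.

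Both assertions hold with $K':=(qb_1)^nM/\kappa$.
\end{proof}

\end{document}
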